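\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{a4wide,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}\newcommand{\Nm}{\mathrm N}\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathsf A}\newcommand{\G}{\mathsf G}\newcommand{\K}{\mathsf K}\newcommand{\HH}{\mathsf H}
\newcommand{\OO}{\mathcal O}\newcommand{\LL}{\mathcal L}\newcommand{\PP}{\mathcal P}\newcommand{\MM}{\mathcal M}
\newcommand{\fq}{\mathfrak q}\newcommand{\fe}{\mathfrak e}

\begin{document}

\title{Primes of the form $x^2+y^{2k}$ and elliptic curves with prime $\Delta$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11N32, 11N36, 11G05}
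\maketitle

{\bf Abstract:} We prove that $x^2+y^{2k}$ represents infinitely many primes for every $k\le 7$. The polynomial $x^2+y^{14}$ takes only about $N^{4/7}$ values up to $N$. The same holds for $27x^2+4y^{2k}$, so that $\Delta=4A^3+27B^2$ is prime infinitely often, even if $A$ is required to be a fourth power. For every $k$, we obtain products of exactly two primes. The main new ingredient is a proof that the matrix of the equation $\det(z,w)=y^k$ has few large singular values when $y$ has many prime factors.\\

{\bf Keywords:} prime values of polynomials, discriminants, elliptic curves, bilinear forms, sieves

\section{Main result}
For $A,B\in\Z$, let $E_{A,B}$ be the curve $y^2=x^3+Ax+B$, and put
$$
\Delta_{A,B}=4A^3+27B^2,\qquad H(E_{A,B})=\max\{|A|^{1/4},|B|^{1/6}\}.
$$
Baier \cite{Ba}, continuing his work with Browning \cite{BB}, counted the curves with square-free $\Delta_{A,B}$ and pointed to the open question whether $\Delta_{A,B}$ is prime infinitely often. If $A$ is a square or a fourth power, then $\Delta_{A,B}$ has the shape $ax^2+c^2y^{2k}$ with $k=3$ or $k=6$. Such a polynomial takes about $N^{1/2+1/(2k)}$ values up to $N$, and as $k$ grows one approaches Landau's problem on primes $x^2+1$.

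Friedlander and Iwaniec \cite{FI1} found the primes $x^2+y^4$, where the exponent is $3/4$. Heath-Brown \cite{HB} reached the exponent $2/3$ with $x^3+2y^3$, and Li \cite{Li} any exponent above $43/67$ by keeping $y$ small. Assuming the existence of exceptional characters, Friedlander and Iwaniec \cite{FI2} treated $x^2+y^6$, and Merikoski \cite{M1} treated $x^2+y^8$. Merikoski \cite{M2} also counted the primes $ax^2+by^3$ under a conjecture on Hecke eigenvalues. Here we reach the exponent $4/7$ unconditionally.

Throughout, $a$ and $c$ are coprime positive integers such that $\Q(\sqrt{-a})$ has class number one.

\begin{theorem}\label{main}
Let $2\le k\le 7$. For large $N$, the number of primes $p\le N$ of the form $ax^2+c^2y^{2k}$ is
\begin{equation}\label{lower}
\gg N^{1/2+1/(2k)}(\log N)^{-2}.
\end{equation}
In particular, $x^2+y^n$ represents infinitely many primes for all $n\le 8$ and for $n=10,12,14$.
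\end{theorem}

\begin{theorem}\label{two}
For every $k\ge2$, the bound \eqref{lower} holds for the number of integers $ax^2+c^2y^{2k}\le N$ which are products of exactly two primes.
\end{theorem}

\begin{corollary}\label{curves}
There are $\gg X^8/\log^2X$ curves $E_{A,B}$ of height at most $X$ with $\Delta_{A,B}$ prime, and $\gg X^7/\log^2X$ such curves with $A$ a fourth power. Moreover, $\gg N^{2/3}/\log^2N$ primes up to $N$ are conductors of elliptic curves over $\Q$.
\end{corollary}

Our values of $y$ have no small prime factors, which accounts for the second logarithm. We do not obtain an asymptotic formula. The condition $k\le7$ enters only in the final sieve calculation.

The argument runs as follows. Factoring in $\Q(\sqrt{-a})$ leads to sums
$$
\sum_y\ \sum_{\det(z,w)=y^k}\alpha(z)\beta(w),\qquad z,w\in\Z^2,\quad |w|^2\asymp n\le N^{1/2},\quad |z|^2\asymp N/n.
$$
A typical $z$ has many partners $w$ if $n>N^{1/2-1/(2k)}$. The method of \cite{FI1} needs $n<N^{1/k}$ as well, which leaves no room for $k\ge3$. We cover the whole range $N^{1/2-1/(2k)+\eps}<n<N^{1/2-\eps}$ for the coefficients which the sieve produces. We take $y$ to be a product of many primes. If $\ell\mid y$, then $z$ and $w$ lie in a common lattice $g\Z^2$ of index $\ell^k$. In the coordinates of this lattice the equation does not depend on $g$, whereas the coefficients become $\beta\circ g$. In sections \ref{graphs} and \ref{flat} we show that the matrix of the equation has few large singular values. Hence the sum can only be large if the functions $\beta\circ g$ correlate with one another. In sections \ref{inv} to \ref{corII} we rule this out.

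Several ingredients have forerunners. Bounding the number of large eigenvalues first and excluding them afterwards is the scheme of Bourgain and Gamburd \cite{BG}. Lemma \ref{sample} is a variant of Chang's lemma \cite{Ch}, and Lemma \ref{heat} is akin to an argument of Arora, Barak and Steurer \cite{ABS}. Sections \ref{inv} and \ref{corI} are in the spirit of the averaged Chowla estimate \cite{MRT} and of the use of additive combinatorics in \cite{GS}. The linear sums follow Fouvry and Iwaniec \cite{FoI}, and the sieve follows \cite{DFI} and \cite{Ha}.

We use the following conventions. All objects may depend on $N$, which tends to infinity along a sequence that we thin out freely. We write $U\lesssim V$ for $|U|\le N^{o(1)}V$. A quantity is \emph{tame} if it is $\lesssim1$, \emph{substantial} if its modulus is $\gtrsim1$, and \emph{negligible} if it is $O(N^{-\delta})$ for some fixed $\delta>0$. What is not negligible is substantial along a subsequence, so statements proved for all sequences hold uniformly. From a substantial average we may discard a part which is $\lesssim 1/R$, by choosing $R=N^{o(1)}$ large enough. Averages over finite sets are denoted by $\E$. We put $\LL=\log N$, and call an integer $v$-\emph{rough} if it has no prime factor below $v$.

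\section{Lattices}

\begin{lemma}\label{lattice}
Let $\Lambda\subset\R^2$ be a lattice, $\mathcal K$ a symmetric convex body, and $v=\operatorname{area}(\mathcal K)/\det\Lambda$. Then $\mathcal K$ contains $O(1+v)$ primitive vectors and $O(v)$ bases of $\Lambda$. For $1\le q\le N^{O(1)}$, there are $\lesssim\operatorname{area}(\mathcal K)$ integer matrices of determinant $q$ with both rows in $\mathcal K$.
\end{lemma}

\begin{proof}
Let $\lambda_1\le\lambda_2$ be the successive minima, so that $\lambda_1\lambda_2\asymp1/v$. The body $t\mathcal K$ contains at most two primitive vectors if $t<\lambda_2$, and $O(t^2v)$ otherwise. If $\mathcal K$ contains a basis, then $\lambda_2\le1$. A primitive vector on the boundary of $t\mathcal K$, $t\le1$, has $O(1/t)$ completions to a basis in $\mathcal K$. Summing dyadically gives $O(1/\lambda_1+v)=O(v)$ bases. For the last claim, sum over the $\lesssim q$ possible row lattices.
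\end{proof}

Call a sublattice of $\Z^2$ \emph{cyclic} if the quotient is cyclic. A vector $w$ divisible by no prime factor of $q$ lies in exactly one cyclic lattice of index $q$, namely $\{z:q\mid\det(z,w)\}$. Let $\mathcal G(q)$ contain one reduced basis matrix of determinant $q$ for each of these lattices. A matrix $g$ is \emph{round} if $\|g\|\lesssim(\det g)^{1/2}$.

A vector of content $e$ lies in $\sum_{d\mid(e,q)}d$ lattices of index $q$. Summing over short vectors, we see that $\lesssim q/R^2$ matrices $g\in\mathcal G(q)$ have $\|g\|>R\sqrt q$. By Lemma \ref{lattice}, each lattice of index $q\le J$ contains $O(J/q)$ primitive vectors with $|w|^2\le J$. We may therefore restrict substantial averages over $\mathcal G(q)$ to round matrices, and we shall do so without comment.

A function on $\Z^2$ has \emph{complexity} at most $M$ if it is a linear combination or integral, of total mass at most $M$, of indicator functions of sets $\{w\equiv w_0\bmod q\}\cap\Omega$ with $q\le M$ and $\Omega$ convex.

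\section{Application of the large sieve}

\begin{lemma}\label{linear}
Fix $\eta>0$ and $\kappa\in\mathbb N$, and put $\delta=\eta/100$. Suppose that $B,D\le N^{O(1)}$, $B\ge N^\eta$, $\iota B\ge N^\eta$ and $B^k\lesssim\iota D$. Let $\mathcal B$ be a set of integers of size $BN^{o(1)}$. Let $\xi_i$ be real numbers of which $\lesssim1$ lie in any interval of length $1/D$ modulo $1$. Put
$$
\mathcal E_i=\sup\Big|\sum_{\substack{b\in\mathcal B\\ b\equiv b_0\bmod q}}\Big(\#\{u\equiv u_0\bmod q:(b^k,u+\kappa b^k\xi_i)\in\Omega\}-\frac{\operatorname{meas}\{s:(b^k,s)\in\Omega\}}{q}\Big)\Big|,
$$
the supremum being over $q\le N^\delta$, $b_0$, $u_0$ and convex $\Omega\subset\R\times[-\iota,\iota]$. Then $\sum_i\mathcal E_i\ll\iota BDN^{-\delta}$.
\end{lemma}

\begin{proof}
First fix $q,b_0,u_0$ and a rectangle $\Omega=I_1\times I_2$. We claim that the sum over $i$ is then $\lesssim\iota BDq^{1/2}N^{-\eta/4}$. This is trivial if $\iota\ge N^{\eta/4}$. Otherwise put $H=N^{\eta/4}/\iota$. Selberg's polynomials bound the number of $u$ from above and below by expressions
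$$
|I_2|/q+O(1/H)+\sum_{0<|h|\le H}c_h\,e(h\kappa b^k\xi_i/q),\qquad c_h\ll\iota.
$$
By Cauchy--Schwarz, the large sieve and the divisor bound, the total error is
$$
\lesssim BD/H+\iota D^{1/2}\big(q(D+HB^k)HB\big)^{1/2},
$$
which proves the claim. Now cut the range of $(b^k,s)$ into $N^{2\delta}\times N^{2\delta}$ equal rectangles and sum the claim over these and over $q,b_0,u_0$. The boundary of a convex set meets $O(N^{2\delta})$ rectangles, each with main term $\lesssim\iota BN^{-4\delta}$.
\end{proof}

\section{Determinant graphs}\label{graphs}
Fix $\eta>0$, put $\eps_0=\eta/(10^6k)$, and fix $0<\tau\le\eps_0/(3k)$. Let $\PP_i\subset(P_i,2P_i]$ be disjoint sets of $\gtrsim P_i$ primes, where $P_i=N^{\tau_i+o(1)}$, $\tau\le\tau_i\le2\tau$ and $\sum\tau_i\le1$. Put
$$
\mathcal B_j=\{p_1\cdots p_j:p_i\in\PP_i\},\qquad B_j=P_1\cdots P_j,\qquad h_j=\tau_1+\dots+\tau_j.
$$
Let $t\ge\eta$ and $h_j-t\ge\eta$. A \emph{$(t,j)$-graph} has as vertex sets $Z$ and $W$ the primitive vectors in two annuli, on which
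$$
|z|^2=B_j^kN^{t+o(1)},\qquad|w|^2=B_j^kN^{-t+o(1)},
$$
the outer radii being at least twice the inner ones. We put $\A(z,w)=B_j^{k-1}$ if $\det(z,w)=b^k$ with $b\in\mathcal B_j$, and $\A(z,w)=0$ otherwise. In this section and the next, norms and kernels refer to averages, so that $\A\beta(z)=\E_w\A(z,w)\beta(w)$. For $\ell\in\PP_j$, let $\A^\ell$ be the part of $\A$ with $\ell\nmid b$. For a cyclic lattice $\Lambda$ of index $\ell^k$, put $\A_\Lambda(z,w)=\ell^k\A^\ell(z,w)1_\Lambda(w)$.

Given $w$ and $b$, there are $\lesssim N^t$ vectors $z$. Hence
\begin{equation}\label{column}
\E_z\A(z,w)\lesssim1,\qquad\E_z(\A-\A^\ell)(z,w)\lesssim1/\ell.
\end{equation}
Given $z$, choose $z^*$ with $\det(z,z^*)=1$ and put $\xi_z=z\cdot z^*/|z|^2$. The neighbours of $z$ are among the vectors
\begin{equation}\label{nbrs}
w=b^kz^*+uz,\qquad b\in\mathcal B_j,\quad u\in\Z,\quad|u+b^k\xi_z|\le\iota,
\end{equation}
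for some $\iota=N^{-t+o(1)}$. If, say, $|z_1|\ge|z_2|$, then $|\xi_z-z_1^*/z_1|\le|z|^{-2}$, and the fraction $z_1^*/z_1$ modulo $1$ determines $z$ up to $O(1)$ choices. Thus Lemma \ref{linear} applies with $D=B_j^kN^t$ and $\eta/2$ in place of $\eta$. Call $z$ \emph{bad} if $\mathcal E_z>\iota B_jN^{-\eta/400}$. The bad vertices form a negligible part of $Z$ and contribute negligibly to $\E_{z,w}\A$. From now on we set $\A(z,w)=0$ for bad $z$.

If $\ell\nmid b$, the cyclic lattice of index $\ell^k$ containing the vector \eqref{nbrs} corresponds to the class $u\overline b^k\bmod\ell^k$. We call these $\ell^k$ lattices \emph{transversal} to $z$. The others form a proportion less than $1/\ell$. It follows that, for all $z$ and $\Lambda$,
\begin{equation}\label{row}
\E_w\A(z,w)\lesssim1,\qquad\E_w\A_\Lambda(z,w)\lesssim1.
\end{equation}

\begin{lemma}\label{sample}
Let $z\in Z$, and let $f\ge0$ be a function on $W$ with $f\lesssim N^{3\eps_0}\A f(z)$. Then, for some fixed $\delta>0$,
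$$
\E_{\ell\in\PP_j}\E_\Lambda\big|\A_\Lambda f(z)-\A^\ell f(z)\big|\ll N^{-\delta}\A f(z).
$$
\end{lemma}

\begin{proof}
We may assume that $z$ is not bad and ignore the lattices which are not transversal. Choosing signs, we bound the left-hand side by $\A(fS)(z)$, where $S=\E_\ell S_\ell$ and $|S_\ell|\le2$. Here $S_\ell=0$ if $\ell\mid b$, and otherwise $S_\ell$ is a real function of $u\overline b^k\bmod\ell^k$ with mean zero. Let $s=\lceil4\eps_0/\tau\rceil$. By H\"older's inequality,
$$
\A(fS)(z)\lesssim\A f(z)\big(N^{3\eps_0}\A(S^{2s})(z)\big)^{1/(2s)}.
$$
We extend the last average to all pairs $(b,u)$ in \eqref{nbrs} and expand $S^{2s}$. The tuples $(\ell_1,\dots,\ell_{2s})$ in which every prime is repeated contribute $\lesssim P_j^{-s}\lesssim N^{-4\eps_0}$. For any other tuple, $\prod S_{\ell_i}$ is periodic in $(b,u)$ with period at most $N^{21k\eps_0}$ and has mean zero in $u$. It therefore contributes $\lesssim N^{42k\eps_0-\eta/400}\le N^{-4\eps_0}$.
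\end{proof}

We now allow functions with values in a finite-dimensional Hilbert space and put
$$
\|\beta\|_*=\sup\big\{\|\E_w\beta(w)\phi(w)\|:\phi\text{ scalar},\ \|\phi\|_2\le1\big\}.
$$
Applying an operator of tame norm increases $\|\cdot\|_*$ by at most a tame factor. By \eqref{column}, \eqref{row} and Schur's test, $\A$ is such an operator.

A \emph{$\rho$-witness} for the graph is a tame function $\beta$ on $W$ with
$$
\|\beta\|_*^2\lesssim N^{-\rho},\qquad\|\A\beta\|_2\gtrsim1
$$
along a subsequence. It certifies that $\A$ has about $N^\rho$ large singular values. Passing to $\alpha=\A\beta$ or $\beta=\A^*\alpha$, we may equally well ask for a tame $\alpha$ on $Z$ with $\|\alpha\|_*^2\lesssim N^{-\rho}$ and $\|\A^*\alpha\|_2\gtrsim1$. Since $\|\beta\|_2^2\le|W|\,\|\beta\|_*^2$, we always have
\begin{equation}\label{trivial}
\rho\le kh_j.
\end{equation}

\begin{lemma}\label{heat}
Let $\G=\A\A^*$ and $\rho>0$. If there is no $\rho$-witness, then for some fixed $\nu$ the pairs with $\G^\nu(z,z')>N^\rho$ contribute negligibly to $\E_{z,z'}\G^\nu(z,z')$.
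\end{lemma}

\begin{proof}
Suppose not, and fix $\nu\ge2$. Weight each path $z_0,\dots,z_\nu$ by $\prod\G(z_i,z_{i+1})$, and put $d_i=\G^i(z_0,z_i)\le N^k$. Along a subsequence, the paths with $d_\nu>N^\rho$ have substantial mass. On each of them there is an $i$ with $1\le i<\nu$, $d_{i+1}>N^\rho$ and $d_i\le d_{i+1}N^{k/(\nu-1)}$, as one sees by going backwards from $i=\nu-1$. We may fix $i$ and a dyadic range $s\le d_{i+1}\le2s$.

Let $\alpha(z)\in L^2(Z)$ be $\sqrt s$ times the indicator function of $\{z_0:\G^{i+1}(z_0,z)\ge s\}$. These sets have density $\lesssim1/s$. So $\alpha$ is tame, and $\|\alpha\|_*^2\lesssim1/s$ by Schur's test. By Cauchy--Schwarz in $(z_0,z_i)$, the mass of our paths is
$$
\lesssim\big(sN^{k/(\nu-1)}\big)^{1/2}s^{-1/2}\|\G\alpha\|_2\lesssim N^{k/(2\nu-2)}\|\A^*\alpha\|_2.
$$
Letting $\nu\to\infty$ slowly, we obtain a $\rho$-witness.
\end{proof}

\section{Bounding the number of large singular values}\label{flat}
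Restricting $z$ to a lattice of index $\ell^k$ leads to one graph if $\ell\mid b$ and to another if $\ell\nmid b$. The next proposition plays them against each other.

\begin{proposition}\label{step}
Let $t\ge2\eta$, $h_j-t\ge2\eta$ and $\rho>0$. Suppose that a $(t,j)$-graph has a $\rho$-witness. Then
\begin{itemize}
\item[(i)] some $(t,j-1)$-graph has a $\rho$-witness;
\item[(ii)] some $(t,j-1)$-graph has a $(\rho+\eps_0)$-witness, or some $(t-k\tau_j,j)$-graph has a $\rho$-witness.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\beta$ be the witness and $\alpha=\A\beta$, so that $\langle\alpha,\A\beta\rangle\gtrsim1$. We extend functions by zero. Let $\A_1$ be a $(t,j-1)$-graph and $\A_2$ a $(t-k\tau_j,j)$-graph with the same first vertex set $Z'$, their annuli being wide enough to contain all vectors which occur below.

Each edge of $\A$ has $\ell\mid b$ for one $\ell\in\PP_j$. It equals $(gz',gw')$ for a unique $g\in\mathcal G(\ell^k)$, and then $\det(z',w')=(b/\ell)^k$. Hence
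\begin{equation}\label{first}
\E_{\ell,g}\big|\langle\alpha\circ g,\A_1(\beta\circ g)\rangle\big|\gtrsim1,
\end{equation}
with $g$ round. We sort the $g$ according to the value of $P_j^{-k/2}g$ to within $1/R$. In each class, the inverse image under $g$ of the annulus defining $Z$ is a fixed region $U$, up to a proportion $\lesssim1/R$ of $Z'$. We make this replacement and keep one class for which \eqref{first} persists.

Let $\tilde g=\ell^kg^{-1}$ and $\Lambda=\tilde g\Z^2$. By Lemma \ref{lattice}, each $\Lambda$ arises from $\lesssim1$ matrices $g$. Put
$$
\alpha_g(z')=1_U(z')\,\E_{w\in W}\A_2^\ell(z',\tilde gw)\beta(w).
$$
By \eqref{column} and \eqref{row} for $\A_2$ and Schur's test, $\alpha_g$ is tame and $\|\alpha_g\|_*^2\lesssim N^{-\rho}$. We have $\det(gz',w)=\det(z',\tilde gw)$. So, apart from the change of region, $\alpha_g$ differs from $\alpha\circ g$ only through bad vertices and edges with $\ell\mid b$, which is negligible in the mean. Thus \eqref{first} gives
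\begin{equation}\label{second}
\|\A_1^*\alpha_g\|_2\gtrsim1
\end{equation}
for a substantial proportion of the pairs $(\ell,g)$. This proves (i).

Suppose now that $\A_1$ has no $(\rho+\eps_0)$-witness. Take $\nu$ from Lemma \ref{heat}, and put $\G_1=\A_1\A_1^*$. Define $\K(z_1,z_2)=1_U(z_1)\G_1^\nu(z_1,z_2)$ if $\G_1^\nu(z_1,z_2)\le N^{\rho+\eps_0}$, and $\K(z_1,z_2)=0$ otherwise. This kernel does not depend on $g$. The function $\gamma_g=\K\alpha_g$ is tame, and $\|\gamma_g\|_*^2\lesssim N^{-\rho}$. We shall show that some $\gamma_g$ is a witness for $\A_2$.

From \eqref{second} and Jensen's inequality we get $\langle\G_1^\nu\alpha_g,\alpha_g\rangle\gtrsim1$, so $\langle\gamma_g,\alpha_g\rangle$ is substantial. Inserting the definition of $\alpha_g$ and applying Cauchy--Schwarz in $w$ gives
$$
\big\langle\gamma_g,\A_{2,\Lambda}(\A_2^\ell)^*\gamma_g\big\rangle\gtrsim1.
$$
By \eqref{column}, we may replace $(\A_2^\ell)^*$ by $\A_2^*$. Put
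$$
F_g(z_1,z_2)=\langle\gamma_g(z_1),\alpha_g(z_2)\rangle,\qquad\HH_\Lambda=\A_{2,\Lambda}\A_2^*\K,\qquad\HH=\A_2\A_2^*\K.
$$
We have shown that $\E_{z_1,z_2}F_g\HH_\Lambda$ is substantial for a substantial proportion of the $g$. On the other hand, $\E_{z_1,z_2}F_g\HH=\|\A_2^*\gamma_g\|_2^2$. So it suffices to prove that the difference is negligible on average over $\ell$ and $g$. We note that $F_g$ is tame, that $\E|F_g|^2\le\|\gamma_g\|_2^2\|\alpha_g\|_*^2\lesssim N^{-\rho}$, and that $\HH_\Lambda$ and $\HH$ are non-negative with tame means.

On the pairs with $\HH(z_1,z_2)\le N^{\rho-2\eps_0}$ we have $\HH_\Lambda\le\ell^k\HH\le N^{\rho-\eps_0}$. By Cauchy--Schwarz, they contribute $\lesssim N^{-\eps_0/2}$ to both averages.

For any other pair, the function $f(w)=(\A_2^*\K)(w,z_2)$ satisfies
$$
f\lesssim N^{\rho+\eps_0}\le N^{3\eps_0}\HH(z_1,z_2)=N^{3\eps_0}\A_2f(z_1).
$$
By Lemma \ref{sample}, the average over $\ell$ and $\Lambda$ of $|\HH_\Lambda-\A_2^\ell\A_2^*\K|$ at this pair is $O(N^{-\delta}\HH(z_1,z_2))$. Finally, $\HH-\A_2^\ell\A_2^*\K$ is non-negative with mean $\lesssim1/\ell$. This proves (ii).
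\end{proof}

\begin{proposition}\label{flatness}
Let $\eps>0$. If $\tau$ is small enough in terms of $k$ and $\eps$, then no $(t,j)$-graph with $t\ge\eps$ and $h_j-t\ge\eps$ has an $\eps$-witness.
\end{proposition}

\begin{proof}
Take $\eta=\eps/(10k)$ and suppose that there is a witness. If $h_j-t>4\eta$, we apply part (i) of Proposition \ref{step}. If $h_j-t\le4\eta$ and $t>3\eta$, we apply part (ii). We repeat this as long as possible. By \eqref{trivial}, the first alternative in (ii) occurs at most $k/\eps_0$ times, and each time $h_j-t$ drops by at most $2\tau$. For small $\tau$, the conditions $t\ge2\eta$ and $h_j-t\ge2\eta$ therefore persist. Each step lowers $t$ or $j$, so the process ends, with $h_j\le7\eta$. Then \eqref{trivial} gives $\eps\le7k\eta$, which is false.
\end{proof}

\section{Invariance under rational matrices}\label{inv}
Let $\phi$ be a tame complex function on $\Z^2$, supported on $|v|^2\lesssim J$, where $J\le N$. Write $\hat\phi(\theta)=\sum_v\phi(v)e(\theta\cdot v)$. We call $\phi$ \emph{major} if $|\hat\phi(\theta)|\gtrsim J$ for some $\theta$ within $N^{o(1)}J^{-1/2}$ of a rational point with tame denominator.

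Suppose now that $\phi$ is supported on primitive vectors. Extend it by zero to $\Q^2$ and put
$$
C(\sigma)=\sum_v\phi(v)\overline{\phi(\sigma v)}\qquad(\sigma\in\mathrm{GL}_2(\Q)).
$$
For coprime $d,d'$, we say that $\sigma$ has \emph{type} $(d,d')$ if it lies in $\mathrm{SL}_2(\Z)\operatorname{diag}(d'/d,1)\mathrm{SL}_2(\Z)$. Its \emph{domain} $\{v\in\Z^2:\sigma v\in\Z^2\}$ is $g\Z^2$ for some $g\in\mathcal G(d)$, and $g'=\sigma g$ is a basis of a cyclic lattice of index $d'$. By Lemma \ref{lattice}, applied to the rows of $g'$,
\begin{equation}\label{count}
\text{there are $\lesssim d$ matrices $\sigma$ with $\|\sigma\|\lesssim1$ and given type and domain.}
\end{equation}

Let $\PP$ be a set of primes in $(D,2D]$, where $N^\eps\le D\le N$, and let $e\in\{1,k\}$. We call $\phi$ \emph{$(\PP,e,j)$-invariant} if
$$
\sum_\sigma|C(\sigma)|\gtrsim JD^{(e+2)j}.
$$
Here $\|\sigma^{\pm1}\|\lesssim1$, and $\sigma$ has a type $(d,d')$ in which $d$ and $d'$ are $e$-th powers of products of $j$ distinct primes from $\PP$. If $D^{ej}\le J$, then $C(\sigma)\lesssim J/D^{ej}$, so invariance means that the trivial bound is attained. In this case it implies
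\begin{equation}\label{pairs}
\sum_{g,g'}\Big|\sum_{x\in\Z^2}\phi(gx)\overline{\phi(g'x)}\Big|\gtrsim JD^{(e+2)j},
\end{equation}
where $g$ and $g'$ are round and as above. Each of them takes $\lesssim D^{(e+1)j}$ values.

\begin{lemma}\label{power}
A $(\PP,e,1)$-invariant function is $(\PP,e,j)$-invariant for every fixed even $j$.
\end{lemma}

\begin{proof}
On square-summable functions on the primitive vectors, define
$$
T\psi(v)=D^{-e-2}\sum_\sigma\operatorname{sgn}(C(\sigma))\,\psi(\sigma v),
$$
with $\sigma$ as in the case $j=1$. Since $C(\sigma^{-1})=\overline{C(\sigma)}$, the operator $T$ is self-adjoint. By \eqref{count}, each type contributes $\lesssim D^{-2}$ to its absolute row sums. We have $\langle\phi,T\phi\rangle\gtrsim J$, and hence $\langle\phi,T^j\phi\rangle\gtrsim J$ by Jensen's inequality.

We expand $T^j$. The tuples $(\sigma_1,\dots,\sigma_j)$ whose types involve a repeated prime contribute $\lesssim J/D$. For any other tuple and any prime $p$, at most one $\sigma_i$ lies outside $\mathrm{GL}_2(\Z_p)$. So if $\sigma=\sigma_j\cdots\sigma_1$ maps a primitive vector to a primitive vector, then all intermediate vectors are primitive, and the tuple contributes at most $D^{-(e+2)j}|C(\sigma)|$. Furthermore, $\sigma$ and the types determine the lattices $(\sigma_i\cdots\sigma_1)^{-1}\Z^2$. By Lemma \ref{lattice}, each $\sigma$ arises from $\lesssim1$ tuples.
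\end{proof}

\begin{lemma}\label{dense}
Let $\phi$ be $(\PP,1,1)$-invariant. Suppose that $\log J/\log D$ tends to a limit which exceeds $1$ and is not $2$ or $4$. Then $\phi$ is major.
\end{lemma}

\begin{proof}
There is a $j\in\{1,2,4,6,\dots\}$ for which $E=D^j$ satisfies $J^{1/2+\delta}\le E\le J^{1-\delta}$ with some $\delta>0$. By Lemma \ref{power}, \eqref{pairs} and Cauchy--Schwarz,
$$
\sum_{h,h'}\Big|\sum_x\phi(hx)\overline{\phi(h'x)}\Big|^2\gtrsim J^2E^2.
$$
Here $x$ runs over the primitive vectors with $|x|\le V=(J/E)^{1/2}N^{o(1)}$. By positivity, we may let $h,h'$ run over \emph{all} integer matrices with entries in $[-G,G]$, where $G=E^{1/2}N^{o(1)}$. The left-hand side equals
$$
\sum_{x_1,x_2}|I(x_1,x_2)|^2,\qquad I(x_1,x_2)=\sum_h\phi(hx_1)\overline{\phi(hx_2)},
$$
and is trivially $\lesssim G^8V^4\lesssim J^2E^2$. So we may discard the pairs for which $|x_1|<V/R$ or $d=\det(x_2,x_1)$ vanishes.

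Let $T=\lfloor G/(VR)\rfloor\gtrsim J^\delta$. For $m\in\{1,\dots,T\}^2$, replace $h$ by the map $x\mapsto hx+\det(x_2,x)m$. This moves the entries by $O(G/R)$, fixes $hx_2$ and adds $dm$ to $hx_1$. With $\phi_d(w)=\E_m\phi(w+dm)$, it follows that
$$
I(x_1,x_2)\lesssim\sum_h|\phi_d(hx_1)|+G^4/R.
$$
Each $w$ equals $hx_1$ for $\lesssim(G/V)^2$ matrices $h$, and $x_1$ and $d$ determine $x_2$ up to $\lesssim1$ choices. Cauchy--Schwarz and Parseval's identity now give
$$
J\lesssim\E_{0<|d|\le V^2}\sum_w|\phi_d(w)|^2=\int_{[0,1]^2}|\hat\phi(\theta)|^2\ \E_d\big|\E_me(dm\cdot\theta)\big|^2\,d\theta.
$$
As $\int|\hat\phi|^2\lesssim J$, the set on which the second factor is substantial contributes $\gtrsim J$ to $\int|\hat\phi|^2$. On this set, $\|d\theta_i\|\lesssim1/T$ for $\gtrsim V^2$ values of $d$, for $i=1,2$. Vinogradov's lemma \cite[Lemma 3.2]{GT} provides a tame $q$ with $\|q\theta_i\|\lesssim1/(TV^2)\lesssim J^{-1/2}$. Such $\theta$ form a set of measure $\lesssim1/J$, so $|\hat\phi(\theta)|\gtrsim J$ for one of them.
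\end{proof}

\section{Estimation of correlations I}\label{corI}
Let $\OO$ be the ring of integers of $\Q(\sqrt{-a})$, with norm $\Nm$. We identify it with $\Z^2$. Let $\lambda>0$ be fixed and small, let $N^\lambda\le L\le N^{2\lambda}$, and let $\mathcal Q$ be the set of inert primes in $(L,2L]$. Let $\beta$ be a tame function on $\OO$, supported on $\Nm w\asymp n$, where $N^{1/4}\le n\le N^{1/2}$. Write $\beta_0$ for its restriction to primitive vectors. We call $\beta$ \emph{coherent} if $\beta_0$ is $(\mathcal Q,k,1)$-invariant. The letter $u$ will run over one generator of each prime ideal whose norm is a prime in $(D,2D]$.

Let $g,g'$ be bases, of positive determinant, of cyclic lattices whose indices are composed of inert primes. In terms of their columns $c_i,c_i'\in\OO$, put
$$
\operatorname{Res}(g,g')=\Nm(c_1c_2'-c_2c_1')\,\Nm(c_1\overline{c_2'}-c_2\overline{c_1'}).
$$
If $\Nm u=\Nm u'=p$ and the lattices $\{v:u\mid gv\}$ and $\{v:u'\mid g'v\}$ coincide, then $p\mid\operatorname{Res}(g,g')$. If $\operatorname{Res}(g,g')=0$, then $g'=\mu g$ for some $\mu\in\Q(\sqrt{-a})$, because conjugation reverses orientation. Here $\mu$ is a unit, since both lattices generate the unit ideal.

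\begin{lemma}\label{small}
Let $N^\eps\le D\le n^{1/3}$ and $\beta(w)=\sum_{uw'=w}\beta_1(u)\gamma(w')$, where $\beta_1$ and $\gamma$ are tame and $\gamma$ is supported on $\Nm w'\asymp n/D$. If $\lambda$ is small enough in terms of $k$ and $\beta$ is coherent, then $\gamma$ is major.
\end{lemma}

\begin{proof}
Choose an even $j$ such that $L_1=L^j$ satisfies
$$
n^{2/(3k+3)}\le L_1\le n^{2/(3k)}N^{-\lambda},
$$
and put $J=n/L_1^k$. Then $D^2\le L_1^{k+1}$ and $J\ge DN^\lambda$. There are at least three such $j$, so we can arrange that the limit in Lemma \ref{dense} is not $2$ or $4$. By Lemma \ref{power} and \eqref{pairs}, there are $\gtrsim L_1^{k+1}$ matrices $g'$ for which $\phi=\overline{\beta_0}\circ g'$ satisfies
\begin{equation}\label{corr}
\sum_\ell\sum_{g\in\mathcal G(\ell^k)}\epsilon_g\sum_v\beta_0(gv)\phi(v)\gtrsim nL_1.
\end{equation}
Here $\ell$ runs over the products of $j$ distinct primes in $\mathcal Q$, $|\epsilon_g|\le1$, and $\epsilon_g=0$ unless $g$ is round. We first show that each such $\phi$ is major.

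For $w$ coprime to $\ell$, put $\Phi_\ell(w)=\epsilon_g\phi(g^{-1}w)$, where $w\in g\Z^2$, and put $\Phi_\ell(w)=0$ otherwise. This function is supported on primitive vectors. So the sum \eqref{corr} equals $\sum_{\ell,u,w'}\beta_1(u)\gamma(w')\Phi_\ell(uw')$, and Cauchy--Schwarz in $\ell$ and $w'$ gives
$$
\sum_{u_1,u_2}\sum_\ell\Big|\sum_{w'}\Phi_\ell(u_1w')\overline{\Phi_\ell(u_2w')}\Big|\gtrsim nL_1D.
$$
We may drop the terms in which $p_1=\Nm u_1$ and $p_2=\Nm u_2$ are equal. Fix the lattice $g_1\Z^2$ containing $u_1w'$. It determines the lattice $g_2\Z^2$ containing $u_2w'$. The matrix
$$
\sigma=g_2^{-1}u_2u_1^{-1}g_1
$$
has tame norm, type $(p_1,p_2)$ and domain $\{v:u_1\mid g_1v\}$. On substituting $v=g_1^{-1}u_1w'$, the sum over $w'$ becomes $C(\sigma)$. The condition $(w',\ell)=1$ has been removed here at a cost $\lesssim1+J/(DL)$. If $m(\sigma)$ is the number of triples $(g_1,u_1,u_2)$ giving $\sigma$, we conclude that
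$$
\sum_\sigma m(\sigma)|C(\sigma)|\gtrsim JDL_1^{k+1}.
$$

Now $\sigma$ determines its domain and its kernel modulo $p_2$, which is $\{v:\overline{u_2}\mid g_1v\}$. So if two triples give the same $\sigma$, then $p_1p_2\mid\operatorname{Res}(g_1,g_1')$. This leaves $O(1)$ choices for the $u_i$ and $u_i'$, unless $g_1'$ is a unit multiple of $g_1$. Hence
$$
\sum_\sigma m(\sigma)^2\lesssim L_1^{2k+2}+L_1^{k+1}D^2\lesssim L_1^{2k+2},
$$
and so $\sum|C(\sigma)|^2\gtrsim J^2D^2$. As $C(\sigma)\lesssim J/D$, the function $\phi$ is $(\PP,1,1)$-invariant, where $\PP$ consists of the norms $\Nm u$. By Lemma \ref{dense}, it is major.

Next we pass from $\beta_0\circ g'$ to $\beta_0$. A tame denominator is coprime to $\det g'$. So the frequency $\theta$ which we found satisfies $e(-\theta\cdot v)=e(\theta'\cdot g'v)$, where $\theta'$ is within $N^{o(1)}n^{-1/2}$ of a rational point with tame denominator. After rounding and pigeonholing, $\theta'$ is independent of $g'$. Thus $f(w)=\beta_0(w)e(\theta'\cdot w)$ satisfies
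\begin{equation}\label{down}
\Big|\sum_{w\in\Lambda}f(w)\Big|\gtrsim\frac n{\det\Lambda}
\end{equation}
for a substantial proportion of the cyclic lattices $\Lambda$ of index $(\ell_1\cdots\ell_j)^k$, $\ell_i\in\mathcal Q$.

Let $F$ be tame and supported on $|v|^2\lesssim J'$, where $J'\ge L^{4k}$. Averaging over the cyclic lattices of index $\ell^k$, we have
$$
\sum_{\ell\in\mathcal Q}\E_\Lambda\Big|\ell^k\sum_{v\in\Lambda}F(v)-\sum_vF(v)\Big|^2\ll\sum_{\ell\in\mathcal Q}\ \sum_{\substack{\xi\in\ell^{-k}\Z^2/\Z^2\\\xi\ne0}}|\hat F(\xi)|^2\lesssim J'^2.
$$
For the first step, note that the dual group of $\Z^2/\Lambda$ contains at most $\ell^i$ points of order $\ell^i$, and that each such point occurs for a proportion at most $\ell^{-i}$ of the $\Lambda$. The second step is the two-dimensional large sieve \cite{Hu}. We apply this to $F=f\circ g$ for round $g\in\mathcal G((\ell_1\cdots\ell_{j-1})^k)$. Since $|\mathcal Q|\gtrsim L$, we find that \eqref{down} holds with $j-1$ in place of $j$. After $j$ steps, $\beta_0$ is major.

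Finally, we detect primitivity by $\sum_{e\mid w}\mu(e)$. The terms $e>R$ contribute $\lesssim n/R$, so $\beta$ is major. Fixing $u$, we see that $\gamma$ is major.
\end{proof}

\section{Estimation of correlations II}\label{corII}
The following lattice point argument is modelled on \cite{Da}.

\begin{lemma}\label{smooth}
Let $N^\eps\le D\le n^{1/2}N^{-\eps}$ and
$$
\beta(w)=\sum_u\xi_u(w)\Big(1_{u\mid w}-\frac1{\Nm u}\Big),
$$
where the $\xi_u$ are tame, supported on $\Nm w\asymp n$, and of complexity at most $M=N^{\eps/100}$. If $\lambda\le\eps/(1000k)$, then $\beta$ is not coherent.
\end{lemma}

\begin{proof}
Put $J=n/L^k$. By \eqref{pairs}, it suffices to show that $J^{-1}\sum_v\beta_0(gv)\overline{\beta_0(g'v)}$ is negligible for round $g,g'$ of determinants $\ell^k\ne\ell'^k$. We replace the condition of primitivity by $\sum_{e\mid w,\,e\le M}\mu(e)$, at a cost $\lesssim JL^k/M$.

We have $0<\operatorname{Res}(g,g')\lesssim L^{4k}$, which is less than $D$. Hence
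$$
\Lambda(u,u')=\{v:u\mid gv,\ u'\mid g'v\}
$$
always has index $\Nm u\,\Nm u'$. Let $\lambda(u,u')\ll D$ be the length of its shortest non-zero vector. For given $u,u'$, we are left with a combination, of mass at most $M^{12}$, of sums
$$
\sum_{\substack{v\in\Omega\\v\equiv v_0\bmod q}}\Big(1_{u\mid gv}-\frac1{\Nm u}\Big)\Big(1_{u'\mid g'v}-\frac1{\Nm u'}\Big),
$$
where $q\le M^4<D$ and $\Omega$ is convex of diameter $\lesssim\sqrt J$. When we count lattice points, the four area terms cancel, and the error is $\lesssim1+\sqrt J/\lambda(u,u')$. A non-zero vector of length $O(D)$ lies in $O(1)$ of the lattices $\Lambda(u,u')$. So the total error is
$$
\lesssim M^{12}\Big(D^2+\sqrt J\sum_{0<|v|\ll D}\frac1{|v|}\Big)\ll M^{12}D\sqrt J\le M^{12}L^{k/2}N^{-\eps}J.\qedhere
$$
\end{proof}

\section{Reduction to linear and bilinear sums}
Replacing $a$ by $4a$ if necessary, we assume that $ac$ is even. Put
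$$
Y=N^{1/(2k)},\qquad X=N^{1/2}Y,\qquad\vartheta=\frac12-\frac1{2k}.
$$
Let $\lambda$ be small, $\tau\le\lambda/3$, and $j=\lfloor(1/(2k)-3\lambda/2)/\tau\rfloor$. Choose powers of two $P_1<\dots<P_j$ in $[N^\tau,N^{\tau(1+\lambda)}]$, and let $\PP_i$ consist of all primes in $(P_i,2P_i]$. Define $L$ by $c^2(2^{j+1}LB_j)^{2k}=N/2$. Then $N^\lambda\le L\le N^{2\lambda}$. We put
$$
\mathcal Y=\{\ell b:\ell\in\mathcal Q,\ b\in\mathcal B_j\},\qquad\mathcal D=\{cy^k+x\sqrt{-a}:y\in\mathcal Y,\ x\in\Z,\ (x,c)=1\}.
$$
There are $\gg\LL^j$ choices of $\mathcal Y$. They are disjoint, and each has $\asymp Y\LL^{-j-1}$ elements.

Fix a smooth $f\ge0$, $f\ne0$, supported on $[1,2]$. We compare the sequences
$$
s_n=f(n/N)\,\#\{\zeta\in\mathcal D:\Nm\zeta=n\},\qquad s_n'=\frac{\mathfrak S}{\kappa_0}\,r(n)\varpi(n).
$$
Here $r(n)$ is the number of ideals of norm $n$, $\kappa_0$ is the residue of the Dedekind zeta function, and
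$$
\varpi(t)=\sum_{y\in\mathcal Y}\frac{f(t/N)}{\sqrt{a(t-c^2y^{2k})}},\qquad
\mathfrak S=\prod_p\Big(1-\frac{\omega(p)}p\Big)\prod_{\mathfrak p\mid p}\Big(1-\frac1{\Nm\mathfrak p}\Big)^{-1}>0,
$$
where $\omega(p)$ is the number of roots of $ax^2+c^2$ modulo $p$. Let $\MM=\sum_ps_p'\asymp N^{1/2}|\mathcal Y|/\LL$. An error is \emph{admissible} if it is $X$ times a negligible quantity.

The $\zeta$ with $(x,y)>1$ give an admissible error, and all other $\zeta\in\mathcal D$ are primitive. The $n$ divisible by $p^2$ for some $p\ge N^\eps$ also give an admissible error in both sequences. For $s_n$ and $p\le N^{1/3}$ this follows by counting $x$ modulo $p^2$. For larger $p$ it follows, as in \cite{Ba}, from Estermann's bound \cite{Es}: for given $y$ and $m\le2N^{1/3}$, the equation $mp^2-ax^2=c^2y^{2k}$ has $\lesssim1$ solutions in our range. We ignore such terms from now on.

Below, $0\le\alpha_m\le1$ is supported on square-free $m$ coprime to $ac$, and $z$ runs over one generator of each ideal. For a function $\beta$ on $\OO$ we put
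$$
\Sigma(\alpha,\beta)=\sum_{zw\in\mathcal D}\alpha_{\Nm z}\,\beta(w)f(\Nm(zw)/N).
$$
If $\beta(w)=\beta_{\Nm w}$ is tame, this equals $\sum\alpha_m\beta_ns_{mn}$ up to an admissible error.

\begin{lemma}\label{typeI}
Let $0<\eps\le1/(2k)$, and let $\alpha$ be supported on $m\le XN^{-\eps}$. Let $\Xi_z$ have complexity at most $N^{\eps/1000}$, with moduli coprime to $\Nm z$. Then in the sum
$$
\sum_z\alpha_{\Nm z}\sum_{\zeta\in\mathcal D}1_{z\mid\zeta}\,\Xi_z(\zeta)f(\Nm\zeta/N)
$$
we may replace $1_{z\mid\zeta}$ by $1/\Nm z$, with an admissible error.
\end{lemma}

\begin{proof}
The ideals of norm $m$ correspond to the roots of $a\nu^2+1\equiv0\bmod m$, in such a way that $z\mid\zeta$ means $x=mu+\nu cy^k$ with $u\in\Z$. By \cite[Proposition 3]{BBDT}, the fractions $\nu/m$ with $D<m\le2D$ satisfy
$$
\sum_{m,\nu}\Big|\sum_{h\le H}c_he(h\nu/m)\Big|^2\ll(D+H)\sum|c_h|^2.
$$
So $O(1)$ of them lie in any interval of length $1/D$. Now apply Lemma \ref{linear} with $\mathcal B=\mathcal Y$ and $\iota=2N^{1/2}/D$.
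\end{proof}

Fix $s\ge1$ and put $v=N^{\eps/(10^4s)}$. Let $\theta^-\le1_{v\text{-rough}}\le\theta^+$ be the sieve weights of level $v^s$ from the fundamental lemma \cite[Chapter 6]{FI3}. Suppose that $\alpha$ is as in Lemma \ref{typeI} and supported on $v$-rough numbers. Then, for any interval $I$,
\begin{equation}\label{sifted}
\sum_m\sum_{n\in I}\alpha_m\theta^\pm(n)s_{mn}=\big(1+O(e^{-s})+o(1)\big)\,\mathfrak S\prod_{p<v}\prod_{\mathfrak p\mid p}\Big(1-\frac1{\Nm\mathfrak p}\Big)\sum_m\frac{\alpha_mr(m)}m\int_{mI}\varpi,
\end{equation}
up to an admissible error. Here the prime factors of $y$ change the local densities by a factor $1+o(1)$. By the fundamental lemma for ideals, the same formula holds with $1_{v\text{-rough}}(n)s'_{mn}$ in place of $\theta^\pm(n)s_{mn}$, and in the wider range $m\le N^{1-\eps}$.

We now let
\begin{equation}\label{range}
N^{\vartheta+\eps}\le n\le N^{1/2-\eps}.
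\end{equation}
The phrase \emph{for small parameters} will mean that $\lambda$ is small enough in terms of $\eps$, and that $\tau$ is then taken small enough.

\begin{proposition}\label{typeII}
Assume \eqref{range}. Let $\beta$ range over the functions in Lemma \ref{smooth}, or over those in Lemma \ref{small} with $\gamma$ taken from a given family which contains no major sequence. Then $\Sigma(\alpha,\beta)$ is admissible for small parameters.
\end{proposition}

\begin{proof}
Fix a small $\lambda$, and suppose that for arbitrarily small $\tau$ there is a sequence with $|\Sigma(\alpha,\beta)|\gtrsim X$. The condition $zw\in\mathcal D$ consists of the equation $\operatorname{Tr}(zw)=2cy^k$ and a congruence modulo $2ac$. We split the variables into classes modulo $2ac$ and separate them in $f$ by Mellin inversion. This multiplies $\xi_u$, or $\beta_1$ and $\gamma$, by the indicator function of a class and by $\Nm(\cdot)^{it'}$ with $t'$ tame. Lemmas \ref{small} and \ref{smooth} still apply, as the complexity changes by a tame factor and such a twist cannot make $\gamma$ major. We may also replace $\beta$ by $\beta_0$.

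Write $\operatorname{Tr}(zw)=\det(\tilde z,w)$, where $z\mapsto\tilde z\in\Z^2$ is linear and injective. If $y=\ell b$, then $(\tilde z,w)=(gg_0z',gg_0w')$ with unique $g\in\mathcal G(\ell^k)$ and $g_0\in\mathcal G(2c)$. Here $\det(z',w')=b^k$, and $z'$ is primitive because $\Nm z$ is square-free. We fix $g_0$ and take $g$ round. Then $(z',w')$ is an edge of a $(t,j)$-graph, where $n=N^{1/2-t+o(1)}$, so that $t\ge\eps$ and $h_j-t\ge\eps/2$. The graph does not depend on $g$.

Consider the function $\boldsymbol\beta(w')=(\beta_0(gg_0w'))_g$, with values in the space of functions of $g$ under the mean square norm. By Cauchy--Schwarz, $\|\A\boldsymbol\beta\|_2\gtrsim1$. Given $\eps'>0$, Proposition \ref{flatness} shows that $\|\boldsymbol\beta\|_*^2\ge N^{-\eps'}$ for infinitely many $N$, once $\tau$ is small enough. Along a diagonal sequence, $\|\boldsymbol\beta\|_*$ is therefore substantial. Bounding the operator norm of the Gram matrix by its Hilbert--Schmidt norm, we get
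$$
\E_{g,g'}\Big|\frac{L^k}n\sum_v\beta_0(gv)\overline{\beta_0(g'v)}\Big|^2\gtrsim1.
$$
The pairs with equal determinants are negligible. For the others the inner sum is $C(g'g^{-1})$, and these matrices are distinct. So $\beta$ is coherent, contrary to Lemma \ref{small} or Lemma \ref{smooth}.
\end{proof}

\section{Evaluation of the bilinear sums}

\begin{proposition}\label{three}
Let $D_1,D_2,D_3\ge N^\eps$, let $n=D_1D_2D_3$ satisfy \eqref{range}, and let $D_1\le n^{1/3}$. For $i=1,2$, let $\beta_i$ be the indicator function of the primes in a subinterval of $(D_i,2D_i]$. Let $0\le\beta_3\le1$ be supported on $(D_3,2D_3]$. Suppose that $\alpha$ and $\beta_3$ are supported on $N^\eps$-rough numbers, and put $\beta=\beta_1*\beta_2*\beta_3$. Then, for small parameters and every $C$,
$$
\sum_{m,l}\alpha_m\beta_ls_{ml}=(1+o(1))\sum_{m,l}\alpha_m\beta_ls'_{ml}+O(X\LL^{-C}).
$$
\end{proposition}

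\begin{proof}
We regard the $\beta_i$ as functions of ideals through the norm, and $\gamma=\beta_2*\beta_3$ as a function on $\OO\subset\mathbb C$. We first construct a model $\gamma^\sharp$ with the same major arcs as $\gamma$, using a twisted form of the approximant in \cite{HB2}.

Let $Q=N^{\eps/10^6}$. Consider the characters
$$
\psi(w)=\chi(w)(w/|w|)^h|w|^{it},\qquad h\in\Z,\quad|h|,|t|\le Q,
$$
where $\chi$ is a primitive character of $(\OO/\fq)^\times$ with $\Nm\fq\le Q$. We write $\int d\psi$ for summation over $\chi,h$ and integration over $t$. With $c_\fe$ denoting the Ramanujan sum of $\OO$, put
$$
\tilde\gamma(\psi)=\frac{\operatorname{covol}\OO}{4\pi^2}\sum_w\frac{\gamma(w)\overline{\psi(w)}}{|w|^2},\qquad
\Lambda_\chi(w)=\frac{\Nm\fq}{\varphi(\fq)}\sum_{\substack{\Nm\fe\le Q\\(\fe,\fq)=1}}\frac{\mu(\fe)}{\varphi(\fe)}c_\fe(w),
$$
$$
\gamma^\sharp(w)=V(w)\int\tilde\gamma(\psi)\psi(w)\Lambda_\chi(w)\,d\psi.
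$$
Here $V$ is a smooth radial cutoff to $\Nm w\asymp D_2D_3$ which equals $1$ on the support of $\gamma$.

By Poisson summation, a smooth average of $\psi\overline{\psi'}$ over $\Nm w\asymp D_i$ is $O((1+|t-t'|)^{-2})$ if $(\chi,h)=(\chi',h')$, and $O(N^{-10})$ otherwise. By duality, the transforms of $\beta_2$ and $\beta_3$ have square integral $O(1)$. Since $\tilde\gamma$ factors, it follows that
\begin{equation}\label{ell1}
\int|\tilde\gamma(\psi)|\,d\psi\ll1.
\end{equation}
As $\Lambda_\chi$ is tame, $\gamma^\sharp$ is tame and has complexity at most $Q^{10}$.

The function $\chi c_\fe$ is a combination of the additive characters of exact conductor $\fq\fe$, with coefficients of modulus $(\Nm\fq)^{-1/2}$. So, for tame $q$, the mean of $\chi\Lambda_\chi$ on a class $w_0\bmod q$ is $\chi(w_0)q^2/\varphi(q\OO)$ if $\fq\mid q$ and $(w_0,q)=1$, and is $0$ otherwise. Poisson summation and Fourier inversion now show that
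$$
\sum_{w\equiv w_0\bmod q}(\gamma-\gamma^\sharp)(w)\,(w/|w|)^{-h}|w|^{-2-it}
$$
is negligible for tame $q,h,t$. Hence $\gamma-\gamma^\sharp$ is never major.

By Proposition \ref{typeII}, we may replace $\gamma$ by $\gamma^\sharp$. Since $\Lambda_\chi(w/u)=\Lambda_\chi(w)$ for $u\mid w$, the same proposition then allows us to replace $1_{u\mid w}$ by $1/\Nm u$. Finally, Lemma \ref{typeI} replaces $1_{z\mid\zeta}$ by $1/\Nm z$. Up to an admissible error, our sum becomes
\begin{equation}\label{model}
\sum_{z,u}\frac{\alpha_{\Nm z}\beta_1(u)}{\Nm(zu)}\int\tilde\gamma(\psi)\overline{\psi(zu)}\sum_{y\in\mathcal Y}\mathfrak S_\chi(y)\,I_\psi(y,zu)\,d\psi.
\end{equation}
Here $\zeta=cy^k+x\sqrt{-a}$, the factor $\mathfrak S_\chi(y)$ is the mean of $1_{(x,c)=1}\chi(\zeta)\Lambda_\chi(\zeta)$ over $x\in\Z$, and
$$
I_\psi(y,zu)=\int_\R(\zeta/|\zeta|)^h|\zeta|^{it}\,V(\zeta/(zu))f(|\zeta|^2/N)\,dx.
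$$
The phase has derivative $(h\sqrt a\,cy^k+tax)/|\zeta|^2$, so the first derivative test gives
\begin{equation}\label{arch}
I_\psi\ll N^{1/2}(1+|h|+|t|)^{-1/2}.
\end{equation}

Next we claim that
\begin{equation}\label{local}
\E_{y\in\mathcal Y}|\mathfrak S_\chi(y)|\ll\LL^{O(1)}(\Nm\fq)^{-1/(5k)}.
\end{equation}
Averaging $1_{(x,c)=1}\chi c_\fe$ over $x$ retains only the additive characters which are trivial on $c\sqrt{-a}$. Write $\fq\fe=d\mathfrak f$ with $d\in\mathbb N$ and $\OO/\mathfrak f$ cyclic. A character of exact conductor $d\mathfrak f$ is faithful on $d\OO/d\mathfrak f$. So nothing is retained unless $\mathfrak f\mid c\sqrt{-a}$. In that case $d^2\asymp\Nm(\fq\fe)$, and $O(d)$ characters remain. By Parseval's identity, the mean square of the result over the real part of $\zeta$ is $O(d/\Nm\fq)=O(\Nm\fe/d)$. The values $cy^k$ fall into any class modulo $d$ with frequency at most $\LL^{O(1)}d^{-1/k+o(1)}$. Hence the mean modulus over $y$ is at most $\LL^{O(1)}(\Nm\fe)^{1/2}d^{-1/(2k)+o(1)}$. The relevant $\fe$ are rational multiples of $O(1)$ ideals, and summing over them gives \eqref{local}.

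By \eqref{ell1}, \eqref{arch} and \eqref{local}, the $\psi$ with $\max(\Nm\fq,|h|,|t|)>\LL^{C'}$ contribute $O(X\LL^{-C})$ to \eqref{model} if $C'$ is large. For the remaining $\psi$ with $(\chi,h)\ne(1,0)$, the Siegel--Walfisz theorem for Hecke characters \cite{Mi}, applied to $\beta_2$, shows that $\tilde\gamma(\psi)$ is smaller than any power of $1/\LL$.

It remains to treat $\chi=1$ and $h=0$. Then $\mathfrak S_1(y)$ is a partial sum of an Euler product with factors $1+O(p^{-2})$ for $p\nmid y$, and $\mathfrak S_1(y)=\mathfrak S+o(1)$. As $\varpi$ is smooth, we may extend the integral over $t$ to $\R$. We have $\operatorname{covol}\OO=\pi/(|\OO^\times|\kappa_0)$. So Mellin inversion turns this part of \eqref{model} into
$$
\frac{\mathfrak S+o(1)}{\kappa_0|\OO^\times|}\sum_{z,u,w}\alpha_{\Nm z}\beta_1(u)\gamma(w)\varpi(\Nm(zuw)),
$$
which is the desired main term.
\end{proof}

Fix $\eta>0$. A \emph{pattern function} is supported on square-free $n=p_1\cdots p_i$, with $p_1<\dots<p_i$, and has the form $F_i(\log p_1/\LL,\dots,\log p_i/\LL)$. Here the $F_i$ are finitely many fixed Riemann integrable functions of compact support in $(0,\infty)^i$. Define the seminorm
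$$
\mathfrak d(\beta)=\limsup_{\lambda\to0}\ \limsup_{\tau\to0}\ \limsup_{N\to\infty}\ \sup_{\mathcal Y,\alpha}\ \frac1\MM\Big|\sum_{m,n}\alpha_m\beta_n(s_{mn}-s'_{mn})\Big|,
$$
where $\alpha$ is supported on $N^\eta$-rough numbers. Suppose that $\beta$ is bounded and supported on square-free $N^\eps$-rough $n\le2N^{1/2}$. Applying \eqref{sifted} with the roles of $m$ and $n$ exchanged, we get
\begin{equation}\label{upper}
\sum_{m,n}\alpha_m|\beta_n|(s_{mn}+s'_{mn})\ll_{\eps,\eta}\MM\sum_n\frac{|\beta_n|r(n)}n+o(\MM).
\end{equation}

\begin{proposition}\label{patterns}
If $\beta$ is a pattern function supported on $[N^\vartheta,N^{1/2}]$, then $\mathfrak d(\beta)=0$.
\end{proposition}

\begin{proof}
By \eqref{upper} and the prime ideal theorem, we may assume that $F_i$ is the indicator function of a small closed box inside the open set
$$
0<x_1<\dots<x_i,\qquad\vartheta<x_1+\dots+x_i<1/2,
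$$
for a single $i$. For $i\ge3$ we have $p_1<n^{1/3}$, and the claim follows from Proposition \ref{three} by dyadic subdivision.

Let $i=2$, so that $p_1\in I_1$ and $p_2\in I_2$, say. Choose $\eps$ small in terms of the box, and let $v$ be as in \eqref{sifted}. Relax the condition that $p_2$ be prime to the condition that it be $v$-rough. This changes $\beta$ by a pattern function with at least three prime factors, and so does not change $\mathfrak d(\beta)$. For primitive $w$, the new function lies between the two functions
$$
\sum_{\Nm u\in I_1}1_{u\mid w}\,1_{I_2}(\Nm w/\Nm u)\,\theta^\pm(\Nm w).
$$
After dyadic subdivision, Proposition \ref{typeII} replaces $1_{u\mid w}$ by $1/\Nm u$. We then apply \eqref{sifted} for each $u$, and its analogue for $s'$ with $mp_1$ in place of $m$. The main terms agree, and we obtain $\mathfrak d(\beta)\ll_{\eps,\eta}se^{-s}$. Now let $s\to\infty$.

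For $i=1$ we relax primality in the same way, using the cases $i\ge2$, and apply \eqref{sifted} directly.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{two}}
For Theorem \ref{two}, let $\alpha$ be the indicator function of the primes exceeding $N^{1/2}$, and $\beta$ that of the primes in $[N^\vartheta,N^{1/2}]$. By Proposition \ref{patterns}, $\sum\alpha_m\beta_ns_{mn}\gg\MM$ for suitable $\lambda,\tau$, all large $N$ and all $\mathcal Y$. The sum of $\MM$ over the sets $\mathcal Y$ is $\gg X/\LL^2$, and a product of at most two primes is the norm of $O(1)$ elements. This proves Theorem \ref{two}. For Theorem \ref{main}, it suffices in the same way to show that $\sum_ps_p\gg\MM$.

Let $k\le7$, so that $\vartheta\le3/7$. Let $\mathcal T$ be the set of integers with a divisor in $[N^{3/7},2N^{1/2}]$. Put $\Xi(n)=\sum\mu(d)$, summed over the divisors $d<N^{3/7}$ of $n$ which have at most one prime factor exceeding $N^{1/7}$.

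Let $n\in[N,2N]\setminus\mathcal T$ be square-free. Then $n$ has no divisor in $[N^{3/7},nN^{-3/7}]$. If $n$ has a prime factor $p\le N^{1/7}$, the terms $d$ and $dp$ cancel, and $\Xi(n)=0$. Otherwise
$$
\Xi(n)=1-\#\{p\mid n:p<N^{3/7}\}.
$$
So $\Xi(n)=1$ if $n$ is prime, and $\Xi(n)\le0$ if not. Writing $\sum^*$ for a sum over square-free $N^\eta$-rough numbers, we deduce that
$$
\sum_ps_p\ge{\sum_n}^*\Xi(n)s_n-{\sum_{n\in\mathcal T}}^*\Xi(n)s_n.
$$

By \eqref{sifted} with $\eps=1/14$ and $v=N^\eta$, we may replace $s$ by $s'$ in the first sum at a cost $O(\eta^{-2}e^{-c_0/\eta}\MM)$, where $c_0>0$ is absolute.

In the second sum, we single out the first subset of the ordered prime factors of $n$ whose product lies in $[N^{3/7},2N^{1/2}]$. By \eqref{upper}, products above $N^{1/2}$ contribute $o(\MM)$. The choice of the subset and the value of $\Xi(n)$ are governed by finitely many linear inequalities in the numbers $\log p/\LL$. We approximate the resulting regions from inside and outside by unions of small cubes, keeping the condition on the size of the product. Each cube gives a sum covered by Proposition \ref{patterns}, and the cubes on the boundary have arbitrarily small total mass with respect to $s'/\MM$. So here too we may replace $s$ by $s'$, at a cost which is an arbitrarily small multiple of $\MM$.

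Choosing $\eta$, $\lambda$ and $\tau$ in turn, and using the prime ideal theorem, we arrive at
\begin{equation}\label{final}
\sum_ps_p\ge\Big(1-\mathcal I-\frac1{100}\Big)\MM
\end{equation}
for large $N$. Here $\mathcal I$ accounts for the composite $n\notin\mathcal T$ with all prime factors above $N^{1/7}$. Those with $i$ prime factors $N^{x_1},\dots,N^{x_i}$ contribute the integral of $-\Xi$ against $dx_1\cdots dx_{i-1}/(x_1\cdots x_i)$ over their region in $x_1+\dots+x_i=1$, taken up to permutation. The density is convex, so its mean over a simplex is at most its mean over the vertices.

Two prime factors give $\Xi=0$. Six or more are impossible, since two disjoint triples would both have product above $N^{3/7}$. There remain four cases.

If $i=3$ and $x_3\ge4/7$, then $\Xi=-1$. The region is the triangle of area $1/98$ with vertices $(1,1,5)/7$, $(2,1,4)/7$ and $(1,2,4)/7$. The contribution is at most
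$$
\frac12\cdot\frac1{98}\cdot\frac{7^3}3\Big(\frac15+\frac18+\frac18\Big)=\frac{21}{80}.
$$

If $i=3$ and all exponents are at most $3/7$, then $\Xi=-2$. The region is the triangle of area $2/49$ whose vertices are the permutations of $(3,3,1)/7$. The contribution is at most
$$
\frac26\cdot\frac2{49}\cdot\frac{7^3}9=\frac{14}{27}.
$$

If $i=4$, then $\Xi\ge-3$. Order the exponents increasingly. Then $x_1+x_2+x_3\ge4/7$. Also $x_2+x_3\le3/7$, since otherwise $x_4>2/7$ and $x_1+x_4<3/7$, forcing $x_1<1/7$. So the three smallest exponents lie in a tetrahedron of volume $1/4116$, whose vertices are $(3,3,3)/14$ and the permutations of $(2,1,1)/7$. The contribution is at most
$$
\frac36\cdot\frac1{4116}\cdot\frac{7^4}6=\frac7{144}.
$$

If $i=5$, then $\Xi\ge-4$. Using only that all exponents are at least $1/7$, we get at most
$$
\frac4{120}\cdot\frac{(2/7)^4}{24}\cdot\frac{7^5}3=\frac7{135}.
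$$

Altogether $\mathcal I<8/9$. Thus \eqref{final} gives $\sum_ps_p\ge\MM/10$, and Theorem \ref{main} follows.

To deduce Corollary \ref{curves}, take $(a,c)=(27,2)$ and $k=3$ or $k=6$, and put $B=x$ and $A=y^2$ or $A=y^4$, respectively. The height of the resulting curve is at most $\Delta_{A,B}^{1/12}$. For the last statement, take $(a,c)=(27,8)$ and $k=3$. If $p=27x^2+64y^6$, then $x$ is odd, and we may choose its sign so that $x\equiv1\bmod4$. The curve
$$
V^2+V=U^3+y^2U+\frac{x-1}4
$$
has discriminant $-p$, and $c_4=-48y^2$ is coprime to $p$. Its conductor is therefore $p$.

\end{document}
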